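# The exact curvature threshold for immersing complete negatively curved surfaces in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider complete simply connected surfaces of negative curvature, under regularity hypotheses weaker than those of Hong, of Cao–Huang–Wang and of Cao–Han–Huang–Wang. We prove that such a surface has an isometric immersion in ℝ³ if and only if its total curvature is finite. The existence statement contains the three earlier theorems. The converse follows from a sharp form of Efimov's theorem, which holds for C² immersions and needs no hypothesis on the derivatives of the curvature.

## 1. Introduction

Throughout, $(M,g)$ is a smooth complete connected surface with Gauss curvature $K=-k^2<0$, and $\rho$ is the distance from a point $o$. If $M$ is simply connected, then $g=d\rho^2+G^2d\theta^2$ in polar coordinates, and we consider the condition

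**(A)** $\partial_\theta\log k$, $\partial_\theta^2\log k$ and $\rho\,\partial_\rho\partial_\theta\log k$ are bounded for $\rho\ge1$.

### Previous results

A simply connected $M$ is known to have a smooth isometric immersion in $\mathbb R^3$ in the following cases.

- **Hong [H].** (A) holds, and $\rho^{1+\alpha}k$ is eventually nonincreasing in $\rho$ for some $\alpha>0$.
- **Cao–Huang–Wang [CHW].** (A) holds, $\rho^{1+\alpha}k$ is eventually nondecreasing for some $\alpha\in(0,\frac12)$, $k=o(1/\rho)$, and $\sup_\theta\int^\infty k\,d\rho<\infty$.
- **Cao–Han–Huang–Wang [CHHW].** The total curvature is finite, and $\rho^{2+2\alpha}|K|=\overline K(\rho)\,a^2(\theta,\rho)$ for large $\rho$, with $\alpha\in(0,\frac12)$ and $\overline K$ monotone. Here $a^{\pm1}$, $\partial_\theta^i\log a$ and $\rho\partial_\rho\partial_\theta^i\log a$ are bounded for $i=1,2,3$, and $\int^\infty\max_\theta|\partial_\rho a|\,d\rho<\infty$.

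In the other direction, Efimov proved that there is no $C^2$ isometric immersion if $K\le-c<0$ [E1], or if $1/k$ varies at most linearly with distance [E2]. Both hypotheses force $|K|\ge c(1+\rho)^{-2}$. See [L] for a recent account.

These results leave open rates such as $K=-1/(\rho^2\log\rho)$. In [CHHW], necessity of finite total curvature is shown only for special solutions of the Gauss–Codazzi system that depend on $\rho$ alone.

### New results

Write $t_\pm=\max(\pm t,0)$. We assume that $\rho^{1+\alpha}k$ is monotone up to an integrable error:

**(R)** For some $\alpha\in(0,1)$, one of the following holds:
$$
(\mathrm R{\uparrow})\quad\int_1^\infty\max_\theta\big[\partial_\rho\log(\rho^{1+\alpha}k)\big]_-\,d\rho<\infty,
\qquad
(\mathrm R{\downarrow})\quad\int_1^\infty\max_\theta\big[\partial_\rho\log(\rho^{1+\alpha}k)\big]_+\,d\rho<\infty .
$$

**Theorem 1.** *Let $M$ be simply connected and satisfy (A) and (R). The following are equivalent.*

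1. *$M$ has a $C^\infty$ isometric immersion in $\mathbb R^3$.*
2. *$M$ has a $C^2$ isometric immersion in $\mathbb R^3$.*
3. $\int_M|K|\,dA<\infty$.

The next theorem assumes neither (A), nor (R), nor simple connectivity.

**Theorem 2.** *If $M$ has a $C^2$ isometric immersion in $\mathbb R^3$, then for every sequence $0\le r_0<r_1<\cdots\to\infty$,*
$$
\sum_n (r_{n+1}-r_n)^2\,\kappa_n<\infty,\qquad\text{where }\ \kappa_n=\min_{r_n\le\rho\le r_{n+1}}|K|. \tag{1}
$$
*In particular, there is no such immersion if $K\le-\kappa(\rho)$ for large $\rho$, where $\kappa$ is nonincreasing and $\int^\infty r\kappa(r)\,dr=\infty$.*

The last assertion follows by taking $r_n=2^n$. It contains both theorems of Efimov, and Theorem 1 shows that its integral condition is sharp.

The implication (3)⇒(1) of Theorem 1 contains all three existence theorems above. Compared with [CHW], it replaces $\int k\,d\rho<\infty$ and $k=o(1/\rho)$ by a necessary and sufficient condition, and it weakens the monotonicity assumption. Compared with [CHHW], it removes the factorization, the bounded variation of the angular factor, and all derivative bounds beyond (A).

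**Example.** Suppose that, for large $\rho$,
$$
K=-\frac{1}{\rho^2(\log\rho)^\beta}\qquad\text{or}\qquad K=-\frac{e^{\sin(\theta+\log\rho)}}{\rho^2(\log\rho)^\beta}.
$$
Both families satisfy (A) and (R↑) with $\alpha=3/4$. Hence an immersion exists exactly when $\beta>1$. Nonexistence for $0<\beta\le1$ is new. In the second family, existence for $1<\beta\le2$ is also new: there $\int k\,d\rho=\infty$, and the factorization of [CHHW] would force $K(0,\rho)/K(\pi,\rho)$ to converge.

The helicoid has infinite total curvature, so (2)⇒(3) needs some hypothesis on $K$. We make no claim about embeddedness.

**Sources of the methods.** Section 2 follows Efimov's strategy [E1, KM] of proving that the spherical image is convex, using a Legendre transform, special curves and an area bound. It also uses the familiar fact that a shortest path in a simple polygon minimizes the variation of each coordinate. The new ingredients are Lemma 3 and its iteration at parabolic scales. Section 3 uses Hong's idea of posing very small Cauchy data on a geodesic, and the damping of the sum of the Riemann invariants observed in [CHW, CHHW]. The new ingredients there are coordinates in which one global system has the zero solution, and barriers with a corrector for the nonintegrable quadratic terms.

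Auxiliary notation is local to each section.

## 2. Proof of Theorem 2

### 2.1. A lemma on gradient maps

Let $Q=[-1,1]^2$, with coordinates $(\xi,\zeta)$, and put
$$
W=\{(\xi,\zeta)\in Q:\max(\xi,\zeta)\ge0\},\qquad Z=W\cap\partial Q.
$$
Thus $W$ is an L-shaped closed disc of area 3, and $Z$ is a connected arc of its boundary.

**Lemma 3.** *Let $u$ be $C^2$ near $Q$, with $\det D^2u\ne0$. Put $(x,y)=(u_\xi,u_\zeta)$, and let $d$ be the path distance in $W$ for the metric $dx^2+dy^2$. If $|\det D^2u|\le1$ on $\mathcal B=\{P\in W: d(0,P)\le12\}$, then $d(0,Z)\le12$.*

*Proof.* Suppose that $\mathcal B\cap Z=\emptyset$. Lengths below refer to $dx^2+dy^2$.

*Step 1: a path along which $y$ varies little.* At each point of $\mathcal B$ there is a number $\vartheta$ with $|y_\xi+\vartheta y_\zeta|<2$. This is clear if $y_\zeta\neq0$. If $y_\zeta=0$, the symmetry of $D^2u$ gives $y_\xi^2=|\det D^2u|\le1$.

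The condition is open in the point and convex in $\vartheta$. A partition of unity therefore gives a smooth bounded function $\vartheta$ on $\mathbb R^2$ that satisfies it on $\mathcal B$. Let $\beta$ be the integral curve of $\partial_\xi+\vartheta\partial_\zeta$ from $0$, stopped when it first reaches $\partial Q$. It runs for time at most 1 and stays in $\{\xi\ge0\}$. So it joins $0$ to $Z$ in $W$, and
$$
\int_{\beta\cap\mathcal B}|dy|\le2. \tag{2}
$$

*Step 2: level sets and a shortest path.* Let $\gamma$ be a shortest path in $W$ from $0$ to $Z$, parametrized by arclength. Its length exceeds 12. Almost every $t\in\mathbb R$ has the following properties:

- $t$ is not the value of $y$ at a corner of $W$ or at an endpoint of $\gamma$;
- $t$ is a regular value of $y$ on each side of $W$;
- $y\circ\gamma$ takes the value $t$ finitely often, and never as a local extremum.

The last property holds because $y\circ\gamma$ is Lipschitz and a function has only countably many local extreme values.

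Fix such a $t$. Since $(x,y)$ are local coordinates, $x$ is strictly monotone along each component of $W\cap\{y=t\}$. Hence each component is an arc $\Lambda$ meeting $\partial W$ exactly at its endpoints, and transversally. It divides $W$ into two parts, which are distinguished near $\Lambda$ by the sign of $y-t$.

The path $\gamma$ meets $\Lambda$ at most once. Indeed, a subarc of $\Lambda$ has length $|\Delta x|$. By minimality, a piece of $\gamma$ with the same endpoints would have length at most $|\Delta x|$. Then $y$ would be constant on that piece, contrary to the choice of $t$.

If $\gamma$ does meet $\Lambda$, then $y\circ\gamma-t$ changes sign there. So $\Lambda$ separates the endpoints of $\gamma$.

*Step 3: counting.* Let $n(t)$ be the number of $s\in[0,11]$ with $y(\gamma(s))=t$. These points lie on distinct arcs $\Lambda$, and there are two possibilities for each arc.

- If $\Lambda\not\subset\mathcal B$, then $\Lambda\cap\mathcal B$ has length at least 1.
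- If $\Lambda\subset\mathcal B$, then $\Lambda$ misses the connected set $Z$, so it separates $0$ from $Z$. Hence it contains a point of $\beta\cap\mathcal B$.

Therefore
$$
n(t)\le \operatorname{length}(\mathcal B\cap\{y=t\})+\#(\beta\cap\mathcal B\cap\{y=t\}).
$$
Integrate in $t$. The area and coarea formulas, together with (2), give
$$
\int_{\gamma|[0,11]}|dy|\le\int_{\mathcal B}|\det D^2u|\,d\xi\,d\zeta+2\le5 .
$$
Exchanging $\xi$ and $\zeta$ gives the same bound for $|dx|$ along the same path. But $\gamma|[0,11]$ has length $11>5+5$, a contradiction. ∎

### 2.2. Convexity of the spherical image

Assume that $M$ is $C^2$ isometrically immersed. It is noncompact, because $K<0$. Suppose that the series (1) diverges.

Replace $M$ by its universal cover, and $\rho$ by its pullback, which is 1-Lipschitz. The Gauss map $N:M\to S^2$ is a $C^1$ local diffeomorphism with Jacobian $K$. A *lift* of a subset of $S^2$ is a continuous right inverse of $N$ on that subset. Compactness of balls in the original surface gives:

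(∗) For each $R$ there is $\delta>0$ such that, whenever $\rho(m)\le R$, the disc of radius $\delta$ about $N(m)$ has a lift through $m$.

Fix $m_0\in M$ and put $P_0=N(m_0)$. Let $U$ be the set of $P\ne-P_0$ for which the shortest arc $[P_0,P]$ has a lift starting at $m_0$. Let $\sigma(P)$ be the endpoint of that lift. Then $U$ is open and star-shaped about $P_0$, and $\sigma$ is a $C^1$ lift of $U$. We regard $\rho$ and $K$ as functions on $U$ by means of $\sigma$.

**Proposition 4.** *For every open hemisphere $\mathbb H$ containing $P_0$, the set $U\cap\mathbb H$ is convex.*

*Proof.* Choose Cartesian coordinates in which the points of $\mathbb H$ are $(-p,-q,1)/\sqrt{1+p^2+q^2}$. Great-circle arcs become segments in the $(p,q)$-plane.

Let $(X_1,X_2,X_3)$ be the immersion composed with $\sigma$. Then $dX_3=p\,dX_1+q\,dX_2$. So $u=pX_1+qX_2-X_3$ has gradient $(X_1,X_2)$ and is $C^2$ on $U\cap\mathbb H$. The formulas for the curvature and metric of a graph give
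$$
\det D^2u=\frac1{K(1+p^2+q^2)^2},\qquad \sigma^*g\le(1+p^2+q^2)\,|d\nabla u|^2 .
$$
Hence, on any bounded part of $U\cap\mathbb H$ and in any fixed affine coordinates,
$$
0<|\det D^2u|\le C/|K|,\qquad \sigma^*g\le C\,|d\nabla u|^2. \tag{3}
$$

It suffices to show that $T\setminus[P_1,P_2]\subset U$ for every nondegenerate closed triangle $T=P_0P_1P_2$ in $\mathbb H$ with $P_1,P_2\in U$. Convexity then follows by slightly prolonging the two sides that issue from $P_0$.

Suppose that this fails for some $T$. Choose new affine coordinates, again called $(p,q)$, with
$$
T=\{0\le p\le1-|q|\},\qquad P_0=(1,0).
$$
Put $f=p+\eta q^2$, where $\eta\in(0,\frac12)$ is so small that
$$
c:=\max_{T\setminus U}f>\eta .
$$
Then $\Omega=T\cap\{f>c\}$ lies in $U$ and misses $[P_1,P_2]$. Constants below may depend on $T$ and $\eta$.

The function $f$ strictly decreases along segments of $T$ issuing from $P_0$. If $P_*\in T\setminus U$ has $f(P_*)=c$, it follows that $[P_0,P_*)\subset\Omega$. By (∗), $\rho$ is unbounded on this segment, since otherwise its lift would extend to $P_*$. We may therefore define
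$$
F(r)=\max\{f(P)-c:\ P\in\Omega,\ \rho(P)\ge r\}\in(0,1].
$$
The maximum is attained because $T\cap\{f\ge c'\}$ is a compact subset of $\Omega$ for $c'>c$. The function $F$ is nonincreasing.

Choose a compact neighbourhood of $[P_0,P_1]\cup[P_0,P_2]$ in $U\cap\mathbb H$, and let $R_0$ be the maximum of $\rho$ on it.

**Claim.** *There are $h_0\in(0,\frac12]$ and $C_1>0$ with the following property. Suppose that $r>R_0$, that $0<h\le h_0\sqrt{F(r)}$, and that $|K|\ge\kappa>0$ wherever $|\rho-r|\le C_1h/\sqrt\kappa$. Then*
$$
F\big(r-C_1h/\sqrt\kappa\big)\ge F(r)+h^2. \tag{4}
$$

To prove the claim, let $P=(\bar p,\bar q)$ attain $F(r)$. It is an interior point of $T$, and $f$ has no critical point, so $\rho(P)=r$. Define the affine map
$$
\Phi(\xi,\zeta)=P+h^2(\xi+\zeta)\,(1,0)+2\eta^{-1/2}h(\xi-\zeta)\,(-2\eta\bar q,1).
$$
Its linear part $L$ satisfies $\|L\|\le Ch$, $|\det L|=4\eta^{-1/2}h^3$ and $\|L^{-1}\|\le Ch^{-2}$. Moreover
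$$
f\circ\Phi=f(P)+h^2\big[\xi+\zeta+4(\xi-\zeta)^2\big].
$$

The bracket is at least $-2$ on $Q$, so $f>c$ on $\Phi(Q)$. Thus $\Phi(Q)$ misses $[P_1,P_2]$. If $h_0$ is small, it also misses the other two sides, because $P$ lies outside their chosen neighbourhood. Hence $\Phi(Q)\subset\Omega$.

The bracket is at least 1 on $Z$. Indeed, on $Z$ either $\xi+\zeta=2-|\xi-\zeta|$, or else $|\xi-\zeta|\ge1$ and $\xi+\zeta\ge-1$.

Put $\tilde u=\sqrt\kappa\,(C_2h^3)^{-1}u\circ\Phi$. By (3), for suitable constants $C_2$ and $C_3$,
$$
0<|\det D^2\tilde u|\le\frac{\kappa}{|K|},\qquad
(\sigma\circ\Phi)^*g\le\frac{C_3^2h^2}{\kappa}\,|d\nabla\tilde u|^2 .
$$
Take $C_1=12C_3$. On the set $\mathcal B$ of Lemma 3 for $\tilde u$, we have $|\rho-r|\le C_1h/\sqrt\kappa$, and so $|\det D^2\tilde u|\le1$. The lemma gives a point of $\Phi(Z)$ at which $\rho\ge r-C_1h/\sqrt\kappa$. At that point $f\ge f(P)+h^2$. This proves the claim.

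Now let $r_n>R_0$ and put $S_n=\sqrt{\kappa_n}\,(r_{n+1}-r_n)/(2C_1)$. Start at the midpoint of $[r_n,r_{n+1}]$ and apply (4) repeatedly, with $\kappa=\kappa_n$ and with $h=h_0\sqrt{F(r)}$ at the current value of $r$. Shorten the last step so that the values of $h$ add up to $S_n$. Since $F$ increases at each step, the process reaches $r_n$ in finitely many steps. Every interval $|\rho-r|\le C_1h/\sqrt{\kappa_n}$ that occurs lies in $[r_n,r_{n+1}]$.

Each unshortened step increases $\sqrt F$ by at least $(\sqrt{1+h_0^2}-1)\sqrt F\ge h_0h/3$. Either the last step has $h\ge S_n/2$, or the other values of $h$ add up to at least $S_n/2$. In both cases
$$
F(r_n)-F(r_{n+1})\ge(h_0S_n/6)^2 .
$$
Since $0<F\le1$, we get $\sum S_n^2<\infty$. This contradicts the divergence of (1). ∎

### 2.3. Conclusion

The set $N^{-1}(-P_0)$ is closed and discrete, so $M'=M\setminus N^{-1}(-P_0)$ is connected. The set $\sigma(U)$ is open in $M'$. We show that it is also closed.

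Suppose that $\sigma(P^i)\to m'\in M'$. Put $P'=N(m')$, and choose an open hemisphere $\mathbb H$ containing $P_0$ and $P'$. Proposition 4 gives $[P_0,P')\subset U$. Let $\sigma'$ be a lift through $m'$ of a small disc $V\subset\mathbb H$ about $P'$. It agrees with $\sigma$ at $P^i$ for large $i$, and hence on the convex set $U\cap V$. So the lift of $[P_0,P')$ extends to $P'$, and $m'=\sigma(P')$.

Thus $\sigma(U)=M'$, so $N$ is injective on $M'$, and $\int_M|K|\,dA\le4\pi$.

On the other hand, take the open ball of radius $(r_{n+1}-r_n)/2$ about a point where $\rho=(r_n+r_{n+1})/2$. These balls are disjoint. Each has at least its Euclidean area, because $M$ is simply connected and $K<0$. Therefore
$$
\int_M|K|\,dA\ge\frac\pi4\sum_n(r_{n+1}-r_n)^2\kappa_n=\infty .
$$
This contradiction proves Theorem 2. ∎

## 3. Proof of Theorem 1

### 3.1. The metric at infinity, and necessity

For $\rho\geq1$ put
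$$
\tau=\log\rho,\qquad \mu=\rho k,\qquad \bar\mu(\tau)=\max_\theta\mu,\qquad h=G/\rho,\qquad H=\rho G_\rho/G .
$$
Since $G_{\rho\rho}=k^2G$, we have $h\ge1$ and $H\ge1$. Let $\|\cdot\|$ be the $C^2$ norm in $\theta$. By (A), $\bar\mu\le C\mu$ and $\|\mu^2\|\le C\bar\mu^2$.

**Lemma 5.** *The total curvature is finite if and only if $\bar\mu\in L^2(0,\infty)$. In that case $\|h\|$ and $\|H\|$ are bounded, and $\|H-1\|\in L^1(0,\infty)$.*

*Proof.* We have $|K|\,dA=\mu^2h\,d\tau\,d\theta$, so finite total curvature implies $\bar\mu\in L^2$.

Conversely, let $\bar\mu\in L^2$. The function $y=G_\rho$ satisfies $y_\tau=\mu^2h$ and $h_\tau+h=y$. The second equation gives $\|h(\tau)\|\le C+\sup_{[0,\tau]}\|y\|$. The first equation and Gronwall's inequality then bound $\|y\|$ and $\|h\|$. In particular the total curvature is finite. Finally, $(h_\tau)_\tau+h_\tau=\mu^2h$ shows that $\|h_\tau\|\in L^1\cap L^\infty$, and $H-1=h_\tau/h$. ∎

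Under (R↓) we have $\bar\mu\le Ce^{-\alpha\tau}$, so statement (3) holds automatically. Under (R↑),
$$
\mu(\theta,\tau')\ge c\,\bar\mu(\tau)\qquad\text{for }\tau\le\tau'\le\tau+2. \tag{5}
$$
With $r_n=e^n$ and $n\ge1$, the $n$-th term of the series (1) is then at least $c'\int_{n-1}^n\bar\mu^2$. So Theorem 2 and Lemma 5 show that statement (2) implies statement (3).

It remains to construct a smooth immersion when $\bar\mu\in L^2$. Note that $\bar\mu$ is then bounded in both cases; under (R↑) this follows from (5).

### 3.2. Coordinates

Take global Fermi coordinates $(x,t)$ along a geodesic through $o=(0,0)$. Then
$$
g=dt^2+B^2dx^2,\qquad B_{tt}=k^2B,\qquad B(x,0)=1,\quad B_t(x,0)=0 .
$$
We have $|t|\le\rho\le|t|+|x|$. The function $\rho(x,\cdot)$ is convex with a strict minimum at $0$, so $\rho_t>0$ for $t>0$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,3]$ and $\chi=1$ on $[4,\infty)$. Redefine $\tau$ on $M$ by
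$$
\tau=\operatorname{sgn}(t)\Big[(1-\chi(|t|))\frac{|t|}4+\chi(|t|)\log\rho\Big].
$$
Since $\log3>1$, we have $\tau_t>0$ everywhere. Thus $(x,\tau)\in\mathbb R^2$ are global coordinates. The curves $x=\text{const}$ are geodesics, and $\tau=\log\rho$ for $t\ge4$. From now on $\partial_x$ and $\partial_\tau$ refer to these coordinates. We give the estimates for $\tau\ge0$; the other half-plane is treated in the same way.

**Convention.** $F=O(f)$ means that $|F|\le C(x)f$ for all $\tau\ge0$ where $F$ is defined, with $C$ locally bounded. No uniformity as $|x|\to\infty$ is required. The strip $0\le t\le5$ is compact over compact $x$-intervals, so it does not affect such estimates when $F$ and $f>0$ are continuous.

For $t\ge4$ write $\theta=\Theta(x,\tau)$ and $\omega=\Theta_\tau$. Let $\psi\in(-\frac\pi2,\frac\pi2)$ be the angle from $\partial_\rho$ to $\partial_t$, and put $Y=\rho\tan\psi$. Along each geodesic, $d\psi=-G_\rho\,d\theta$ and $G\,d\theta=\tan\psi\,d\rho$. These equations become
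$$
\Theta_\tau=e^{-\tau}Y/h,\qquad Y_\tau=(1-H)Y-He^{-2\tau}Y^3 .
$$
In particular $|Y|$ is nonincreasing.

By Lemma 5, for bounded $Y$ the right sides and their $(\Theta,Y)$-derivatives up to order two are bounded by an integrable function of $\tau$. Gronwall's inequality for the variational equations gives
$$
\Theta_x,\ \Theta_{xx},\ Y_x,\ Y_{xx}=O(1),\qquad \omega,\ \omega_x,\ \omega_{xx}=O(e^{-\tau}). \tag{6}
$$
The component of $\partial_x$ normal to the geodesic has length $B=G|\Theta_x|\cos\psi$. Since $B\ge B_t(x,1)(t-1)$ and $G\le C(t+|x|)$, we get $1/\Theta_x=O(1)$.

Orient $\theta$ in each half-plane so that $\Theta_x>0$. Choose a smooth $a>0$ on $M$ with $a=1/\Theta_x$ for $|t|\ge5$.

### 3.3. The Gauss–Codazzi system

Given functions $\lambda_1>\lambda_2$, put $V_i=\partial_\tau+\lambda_i\partial_x$. The form
$$
\mathrm{II}=\frac{2k\sqrt{\det g}}{\lambda_1-\lambda_2}\,(dx-\lambda_1d\tau)(dx-\lambda_2d\tau)
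$$
satisfies the Gauss equation. Its Codazzi equations say that $\nabla_{V_2}V_1+\frac12(V_1\log k)V_2$ is parallel to $V_1$, and likewise with $V_1,V_2$ exchanged. These conditions depend only on the two line fields. In coordinates they are the classical system ([HH]; [CHW, (2.3)]) consisting of
$$
V_2\lambda_1=\frac{\lambda_1-\lambda_2}2\,V_1\log k-\Gamma^x(V_1,V_2)+\lambda_1\Gamma^\tau(V_1,V_2)=:f_1 \tag{7}
$$
and the equation $V_1\lambda_2=f_2$ obtained by exchanging $\lambda_1$ and $\lambda_2$. Here $\Gamma^x,\Gamma^\tau$ are the Christoffel symbols, viewed as bilinear forms. By Bonnet's theorem, a global smooth solution with $\lambda_1>\lambda_2$ gives a smooth isometric immersion.

Direct differentiation gives
$$
V_2(\lambda_1-\lambda_2)=f_1-f_2+(\lambda_1-\lambda_2)\partial_x\lambda_2, \tag{8}
$$
$$
V_2\big[(\lambda_1-\lambda_2)\partial_x\lambda_1\big]=(f_1-f_2)\partial_x\lambda_1+(\lambda_1-\lambda_2)\partial_xf_1, \tag{9}
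$$
and the same identities with the indices exchanged. Here $f_1-f_2$ is a polynomial in $\lambda_1,\lambda_2$ divisible by $\lambda_1-\lambda_2$. The total derivative $\partial_xf_1$ is affine in $\partial_x\lambda_1,\partial_x\lambda_2$.

Put $\lambda_1=aw$ and $\lambda_2=az$. The curves $x=\text{const}$ are geodesics, so $\Gamma^x_{\tau\tau}=0$. Therefore (7) takes the form
$$
w_\tau+az\,w_x=\tfrac A2(w-z)-\tfrac D2(w+z)+c_1w^2+c_2wz+c_3w^2z, \tag{10}
$$
with coefficients smooth on $\mathbb R^2$. The second equation is (10) with $w$ and $z$ exchanged.

We compute the coefficients for $t\ge5$. In the coordinates $(\theta,\tau)$, the two slopes are $W=\omega+w$ and $Z=\omega+z$. Put $n=\partial_\theta\log k$, $\ell=\partial_\theta\log h$ and $m=h^2H$. In these coordinates (7) reads
$$
V_2W=\tfrac12(W-Z)V_1\log\mu-(H-\tfrac12)(W+Z)-\ell WZ-mW^2Z .
$$
Now $V_2W=V_2w+\omega_\tau+a\omega_xz$ and $V_1\log\mu=\partial_\tau\log\mu+nw$. Expanding gives
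$$
A=\partial_\tau\log\mu+a\omega_x-m\omega^2,\qquad D=2H-1+a\omega_x+2\ell\omega+3m\omega^2,
$$
$$
c_1=\tfrac n2-m\omega,\qquad c_2=-\tfrac n2-\ell-2m\omega,\qquad c_3=-m,
$$
where $\partial_\tau\log\mu=\rho\partial_\rho\log\mu+n\omega$.

By (A), (R), Lemma 5 and (6), there is a positive continuous function $\epsilon(\tau)\in L^1(0,\infty)$ such that
$$
a,\ a_x,\ c_i,\ \partial_xc_i,\ A_x,\ D_x=O(1),\qquad D=1+O(\epsilon), \tag{11}
$$
$$
(A+\alpha)_-=O(\epsilon)\ \text{ under (R↑)},\qquad (A+\alpha)_+=O(\epsilon)\ \text{ under (R↓)}. \tag{12}
$$

**Small data.** For a smooth function $J(x)>0$, put $j=J+|J'|+|J''|$. We can make $j$ smaller than any prescribed positive continuous function of $x$, by summing a partition of unity with small positive coefficients. "For small $j$" has this meaning. We always take $j\le1$, and the constants in $O(\cdot)$ will not depend on $J$.

**Continuation.** We use the standard theory of diagonal quasilinear hyperbolic systems [RY, Ch. 1] on the triangles $\{\tau\ge0,\ |x|+\tau\le L\}$. The smooth solution is unique, and it continues as long as $|\lambda_i|\le\frac12$ and its $C^1$ norm stays bounded. Backward characteristics then stay in the triangle. Consequently, at a point where a strict barrier inequality first fails, the gap has nonpositive derivative along $V_1$ and $V_2$.

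### 3.4. Global solution under (R↑)

*Choice of weights.* Put $b=A+D$, $\delta=(1-\alpha)/2$ and
$$
\tilde\mu(\tau)=\int_0^\tau e^{-\delta(\tau-\tau')}\bar\mu(\tau')\,d\tau' .
$$
Then $\tilde\mu\in L^2\cap L^\infty$. Enlarge $\epsilon$ so that $\epsilon\ge e^{-\tau/2}+\bar\mu^2+\tilde\mu^2$. By (11) and (12), there is a smooth $C_0(x)\ge1$ with
$$
b\ge2\delta-C_0\epsilon. \tag{13}
$$
Define
$$
E=\tfrac14\exp\Big(-2C_0(x)\int_\tau^\infty\epsilon\Big),\qquad E_0(x)=E(x,0).
$$
Then $0<E_0\le E\le\frac14$, $E_\tau=2C_0\epsilon E$, and $E_x,E_{xx}=O(1)$.

Let $\hat\mu>0$ be smooth, equal to 1 near $\tau=0$ and equal to $\mu$ for $t\ge5$. Then $A_0:=A-\partial_\tau\log\hat\mu=O(e^{-\tau})$. Choose a smooth $T(x)$ so large that $A_1=\chi(\tau-T(x))A_0$ satisfies $|A_1|\le E_0\epsilon/8$. Set
$$
\phi=\hat\mu\exp\int_0^\tau(A_0-A_1).
$$
The integrand vanishes for $\tau\ge T(x)+4$. So (A) and (6) give
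$$
\phi(x,0)=1,\qquad \partial_\tau\log\phi=A-A_1,\qquad \phi,\ \phi_x,\ \phi_{xx}=O(\bar\mu).
$$

*The normalized system.* Substitute $w=J\phi r$ and $z=-J\phi s$, with data $r=s=1$ at $\tau=0$. The system becomes
$$
\begin{aligned}
r_\tau-\nu s\,r_x&=\tfrac b2(s-r)+A_1r+F_1r^2+F_2rs+F_3r^2s,\\
s_\tau+\nu r\,s_x&=\tfrac b2(r-s)+A_1s-F_1s^2-F_2rs+F_3s^2r,
\end{aligned} \tag{14}
$$
where
$$
\nu=aJ\phi,\quad F_1=c_1J\phi,\quad F_2=a(J\phi)_x-c_2J\phi,\quad F_3=-c_3J^2\phi^2 .
$$
The functions $\nu,F_1,F_2$ and their $x$-derivatives are $O(j\bar\mu)$, and $F_3=O(j^2\bar\mu^2)$.

The function $\bar\mu$ need not be integrable. However, the terms of that size have opposite signs in the two equations, so a corrector can absorb them.

*Barriers.* Let $v^\pm=1\pm E$, and define $u^\pm$ by
$$
u^\pm_\tau+bu^\pm=\nu v^\pm v^\pm_x+(F_1+F_2)(v^\pm)^2,\qquad u^\pm(x,0)=0. \tag{15}
$$
By (13) and $b_x=O(1)$, the kernel $\exp(-\int_{\tau'}^\tau b)$ and its $x$-derivative are $O(e^{-\delta(\tau-\tau')})$. Hence
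$$
u^\pm,\ u_x^\pm=O(j\tilde\mu).
$$
Put $r^\pm=v^\pm+u^\pm$ and $s^\pm=v^\pm-u^\pm$. For small $j$ we have $|u^\pm|\le E_0/2$. Then all four barriers lie in $[\frac12,\frac32]$, and both $r^+-r^-$ and $s^+-s^-$ lie in $[E,3E]$.

Insert $(r^\pm,s^\pm)$ into either equation of (14), and let $\mathcal R^\pm$ be the left side minus the right side. By (15), the terms of first order in $j$ cancel, which leaves
$$
|\mathcal R^\pm\mp E_\tau|\le2|A_1|+O\big(j^2(\bar\mu\tilde\mu+\bar\mu^2)\big)<\tfrac12E_0\epsilon
$$
for small $j$. Consequently
$$
\pm\mathcal R^\pm>\tfrac32C_0\epsilon E. \tag{16}
$$

We claim that $r^-<r<r^+$ and $s^-<s<s^+$ as long as the solution exists. These inequalities hold initially, and for small $j$ they imply $|\lambda_i|\le\frac12$.

Suppose that they first fail at a point where $r=r^\pm$. At that point $s^-\le s\le s^+$, and the first equation of (14) gives
$$
\pm V_2(r^\pm-r)=\pm\mathcal R^\pm+|s^\pm-s|\Big(\tfrac b2+\nu r^\pm_x+F_2r^\pm+F_3(r^\pm)^2\Big).
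$$
By (13), the last factor is at least $\delta-\frac12C_0\epsilon+O(j)$, which is at least $-\frac12C_0\epsilon$ for small $j$. Also $|s^\pm-s|\le3E$. By (16) the right side is positive, which is impossible at a first contact.

If instead $s=s^\pm$, the second equation gives
$$
\pm V_1(s^\pm-s)=\pm\mathcal R^\pm+|r^\pm-r|\Big(\tfrac b2-\nu s^\pm_x-F_2s^\pm+F_3(s^\pm)^2\Big)>0,
$$
with the same contradiction. This proves the claim.

On each triangle, $\lambda_1$ and $\lambda_2$ are therefore bounded, and $\lambda_1-\lambda_2\ge\nu$ is bounded away from zero. By (9), the two functions $(\lambda_1-\lambda_2)\partial_x\lambda_i$ solve a linear system with bounded coefficients along characteristics. Gronwall's inequality bounds the $C^1$ norm. So the solution exists for all $\tau\ge0$, with $\lambda_1>\lambda_2$.

### 3.5. Global solution under (R↓)

Now put $\delta=\alpha/3$. By (11) and (12), there are smooth functions $C_0(x),C_1(x)\ge1$ with
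$$
\max(A,-D)\le-3\delta+C_0\epsilon,\qquad |A_x|+|D_x|\le\delta C_1 .
$$
Define
$$
\Psi_0=J\exp\Big(-2\delta\tau+C_0\int_0^\tau\epsilon\Big),\qquad \Psi_1=C_1e^{\delta\tau}\Psi_0 .
$$
Then $\Psi_0\le\Psi_1=O(j)$ and $\Psi_0\,\partial_x\Psi_i=O(j)\Psi_i$. Take the data $w=-z=J_0(x)$, where $J_0>0$ is smooth and $J_0+|J_0'|<J$. We claim that, for small $j$,
$$
|w|,|z|<\Psi_0,\qquad |w_x|,|z_x|<\Psi_1. \tag{17}
$$

We use the elementary inequality
$$
\tfrac A2(p-q)-\tfrac D2(p+q)\le\max(A,-D)\,p\qquad\text{for }|q|\le p .
$$
If (17) first fails at a point where $\pm w=\Psi_0$, then at that point
$$
\pm V_2w\le(-3\delta+C_0\epsilon+O(j))\Psi_0,\qquad V_2\Psi_0=(-2\delta+C_0\epsilon+O(j))\Psi_0 .
$$
If it first fails at a point where $\pm w_x=\Psi_1$, differentiate (10) in $x$. The terms containing $A_x$ and $D_x$ contribute at most $\delta\Psi_1$, and all the nonlinear terms are $O(j)\Psi_1$. So
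$$
\pm V_2w_x\le(-2\delta+C_0\epsilon+O(j))\Psi_1,\qquad V_2\Psi_1=(-\delta+C_0\epsilon+O(j))\Psi_1 .
$$
In both cases the gap has positive derivative for small $j$, which is impossible. The argument for $z$ is symmetric.

This proves (17). For small $j$ it gives $|\lambda_i|\le\frac12$ and a $C^1$ bound on each triangle, so the solution exists for all $\tau\ge0$. By (8), $\lambda_1-\lambda_2$ solves a homogeneous linear equation along $V_2$, so it stays positive.

### 3.6. Conclusion

The substitution $(\tau,w,z)\mapsto(-\tau,-z,-w)$ turns the problem on the lower half-plane into one of the kind just solved, and it preserves the Cauchy data. Choose $J$ small enough for both half-planes. The two solutions have the same data at $\tau=0$, and the smooth system (10) determines all their derivatives there. They therefore join to a smooth solution on $\mathbb R^2$ with $\lambda_1>\lambda_2$.

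Bonnet's theorem gives a smooth isometric immersion of $M$ in $\mathbb R^3$. Thus statement (3) implies statement (1), which trivially implies statement (2). Together with §3.1, this proves Theorem 1. ∎

## References

[CHHW] W. Cao, Q. Han, F. Huang, D. Wang, *The isometric immersion of negatively curved surfaces with finite total curvature*, arXiv:2308.02832.

[CHW] W. Cao, F. Huang, D. Wang, *Isometric immersion of complete surfaces with slowly decaying negative Gauss curvature*, arXiv:1605.09491.

[E1] N. V. Efimov, *Generation of singularities on surfaces of negative curvature*, Mat. Sb. 64 (1964), 286–320.

[E2] N. V. Efimov, *Differential criteria for homeomorphism of certain mappings with application to the theory of surfaces*, Mat. Sb. 76 (1968), 499–512.

[H] J.-X. Hong, *Realization in ℝ³ of complete Riemannian manifolds with negative curvature*, Comm. Anal. Geom. 1 (1993), 487–514.

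[HH] Q. Han, J.-X. Hong, *Isometric Embedding of Riemannian Manifolds in Euclidean Spaces*, Amer. Math. Soc., 2006.

[KM] T. Klotz Milnor, *Efimov's theorem about complete immersed surfaces of negative curvature*, Adv. Math. 8 (1972), 474–543.

[L] S. Li, *Existence of semiglobal $W^{2,p}$-isometric immersions for negatively curved surface metrics with unbounded second fundamental form*, arXiv:2607.18792.

[RY] B. L. Rozhdestvenskii, N. N. Yanenko, *Systems of Quasilinear Equations and Their Applications to Gas Dynamics*, Amer. Math. Soc., 1983.
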